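\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\vf}{\varphi}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}
\title[Exceptional centres in the lattice point problem]
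{Exceptional centres\\ in the lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the set of centres with a given growth of the
lattice point remainder can be. For a planar convex body with $C^2$
boundary of positive curvature, the centres at which the remainder has
growth exponent at least $\theta\in[3/5,2/3]$ form a set of Hausdorff
dimension at most $(4-6\theta)/(2\theta-1)$. For a generic body this
bound is attained for all $\theta$ simultaneously. For smooth bodies
it improves by a constant factor. In particular, for almost every
centre the error in the circle problem is $O(R^{578/971+\eps})$. We
also show that the error in the sphere problem is $O(R^{7/6+\eps})$
for almost every centre.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
\subsection{Notation}
The following conventions are in force everywhere below.
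\begin{enumerate}
\item[$\bullet$] $d\in\{2,3\}$, $\ \T^d=\R^d/\Z^d$ and
$p=\frac{2(d+1)}{d-1}$, so that $p=6$ or $p=4$.
\item[$\bullet$] $e(t)=e^{2\pi it}$ and
$\hat f(k)=\int f(z)\,e(-k\cdot z)\,\dr z$.
\item[$\bullet$] $\dim$ is the Hausdorff dimension, $\mathcal H^s$ is
the Hausdorff measure and $|\Omega|$ is the volume of $\Omega$.
\item[$\bullet$] $X\lesssim Y$ means $X\leq CY$, where $C$ may depend
on the body, on fixed auxiliary functions and on fixed exponents.
$X\approx Y$ means $X\lesssim Y\lesssim X$.
\item[$\bullet$] $T$ is a large parameter and $\eps>0$ is a small one,
with $2/\eps\in\Z$. We write $X\lessapprox Y$ if
$X\leq C_\eps T^{C\eps}\,Y$ with $C$ independent of $\eps$.
\item[$\bullet$] An estimate containing the exponent $-\ell$ holds for
every $\ell>0$.
\end{enumerate}

\subsection{Lattice point remainder}
Let $\Omega\subset\R^d$ be a convex body containing the origin in its
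interior, with $C^2$ boundary and positive principal curvatures. If
$d=2$, we call it an {\it oval}. Let
$\rho(z)=\min\{r\geq0:z\in r\Omega\}$ be its gauge and
$h(k)=\max_{y\in\Omega}k\cdot y$ its support function. For $x\in\T^d$
set
\begin{equation}\label{def:D}
N(x,R):=\#\{n\in\Z^d:\rho(n+x)\leq R\},\qquad
D(x,R):=N(x,R)-|\Omega|R^d .
\end{equation}
Thus $N(x,R)$ counts the lattice points in $R\Omega-x$; disregarding
the sign, we call $x$ the {\it centre}. For a ball, $D(x,R)$ is the
remainder in Weyl's law on a flat torus with Aharonov--Bohm flux $x$
(see \cite{BCDL}). We are interested in the {\it growth exponent}
\begin{equation}\label{def:beta}
\beta(x):=\limsup_{R\to\infty}\frac{\log(1+|D(x,R)|)}{\log R}\,.
\end{equation}

By van der Corput's theorem \cite{vdC}, for every oval
\begin{equation}\label{vdc}
\beta(x)\leq 2/3,\qquad\forall x\in\T^2 .
\end{equation}
Jarn\'{\i}k's convex curves through many lattice points \cite{Ja} show
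that curvature bounds alone cannot give more. For smooth ovals Huxley
\cite{Hu2} proved that
\begin{equation}\label{huxley}
|D(x,R)|\lesssim R^{131/208+\eps},\qquad R\geq1,
\end{equation}
uniformly in $x$; here $131/208=0.6298\ldots$ For the disc centred at
the origin this was improved in \cite{LY} and \cite{CGZZ}, and Hardy's
conjecture is that the true exponent is $1/2$. For smooth bodies in
$\R^3$ the classical exponent is $3/2$ \cite{Hl}; it has been lowered
to $231/158$ in \cite{Guo}. For the ball centred at the origin
Heath-Brown \cite{HB} obtained $21/16$, and this was recently improved
in \cite{BK}. The last two results rely on character sums and are tied
to the arithmetic of the centre.

\subsection{Discussion}\label{intro:disc}
The study of a variable centre goes back to Kendall \cite{Ke}, who
showed that $\|D(\cdot,R)\|_{L^2(\T^2)}\lesssim R^{1/2}$ for smooth
ovals. Higher moments were estimated in \cite{Hu3}, \cite{BCGT} and
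\cite{CGG}; see also the survey \cite{Sch}. These results say that, for
a given $R$, most centres are good. They say much less about a
{\it fixed} centre, because the exceptional set moves with $R$. For
instance, Huxley's fourth moment \cite{Hu3}, combined with the
monotonicity of $N(x,\cdot)$ and the Borel--Cantelli lemma, yields only
$\beta(x)\leq4/5$ almost everywhere. This is weaker than \eqref{vdc}.
The theorems of van der Corput, Jarn\'{\i}k and Kendall therefore leave
open the following question.

\begin{problem}\label{problem}
How large can the set of centres with $\beta(x)\geq\theta$ be?
\end{problem}

We solve this problem completely in the class of all ovals, and prove
stronger upper bounds for smooth ovals and for the ball. A question of
the same kind for polygons, with the lattice as the variable, is
studied in \cite{Pol}.

The answer can be guessed from the formal expansion
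$$
D(x,R)\ \sim\ R^{1/2}\sum_{k\ne0}c_k\,|k|^{-3/2}
\cos\Big(2\pi\big(k\cdot x-Rh(k)\big)+\frac{3\pi}4\Big),
\qquad c_k\approx1 .
$$
The directions of the lattice vectors of length at most $K$ are
$K^{-2}$-separated. Hence a $C^2$-small change of $h$ can align their
phases at a radius $R_0$ slightly larger than $K^3$, with any
prescribed centre $\alpha$. The alignment then recurs at $R=mR_0$,
$x=m\alpha$ for every integer $m$. Up to the radius $T$ this produces
about $T/K^3$ discs of radius $1/K$ on which the remainder reaches
$(TK)^{1/2}$. Setting $(TK)^{1/2}=T^\theta$, we get $T^{4-6\theta}$
discs of radius $T^{1-2\theta}$. The main task is to prove that no oval
can do worse.

\subsection{Plan of the paper}
The results are stated in Section \ref{main}. Section \ref{dec}
contains the weighted decoupling inequality on which the upper bounds
rest. The upper bounds themselves are proved in Section \ref{upper},
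and the lower bound in Section \ref{lower}.

\section{Main results}\label{main}
\subsection{Dimension of the exceptional set}
Denote
$$
s(\theta):=\frac{4-6\theta}{2\theta-1}\,.
$$
This function decreases from $2$ to $0$ on the interval $[3/5,2/3]$.

\begin{theorem}\label{thm:upper}
For every oval and every $\theta\in[3/5,2/3]$,
$$
\dim\{x\in\T^2:\beta(x)\geq\theta\}\ \leq\ s(\theta).
$$
\end{theorem}

Solving the equation $s(\theta)=t$, we immediately obtain

\begin{corollary}\label{cor:measure}
Let $0<t\leq2$, and let $\nu$ be a Borel measure on $\T^2$ vanishing on
all sets of dimension less than $t$. Then
$\beta(x)\leq\frac{t+4}{2t+6}$ for $\nu$-almost all $x$.
\end{corollary}

For example, the exponent is at most $5/8$ at almost every point of any
rectifiable curve, and at most $3/5$ at almost every point of the
torus.

\subsection{Lower bound}
Regard $h$ as a function of the polar angle. Ovals correspond to the
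functions $h\in C^2(\R/2\pi\Z)$ with $h>0$ and $h+h''>0$. These form an
open subset of a Banach space, and we call a property {\it generic} if
it holds on a dense $G_\de$ subset of it.

\begin{theorem}\label{thm:lower}
For a generic oval, the range of the function $\beta$ is exactly
$[3/5,2/3]$, and
$$
\dim\{x\in B:\beta(x)=\theta\}\ =\ s(\theta)
$$
for every $\theta\in[3/5,2/3]$ and every disc $B\subset\T^2$.
\end{theorem}

Theorems \ref{thm:upper} and \ref{thm:lower} together answer Problem
\ref{problem}. Note that a generic oval violates Hardy's bound at
{\it every} centre.

\subsection{The circle problem}
Any uniform improvement of \eqref{vdc} lowers the whole dimension
curve.

\begin{theorem}\label{thm:smooth}
Let $\Omega$ be a $C^\infty$ oval and let $1/2<\theta_0\leq2/3$. Assume
that $|D(x,R)|\lesssim R^{\theta_0}$ for all $x$ and all $R\geq1$. Then
$$
\dim\{x:\beta(x)\geq\theta\}\ \leq\ (3\theta_0-1)\,s(\theta),\qquad
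\frac{6\theta_0-1}{9\theta_0-1}\leq\theta\leq\frac23\,.
$$
\end{theorem}

The right-hand side equals $2$ at the left endpoint. In view of
\eqref{huxley}, we have

\begin{corollary}\label{cor:circle}
For the disc, and for every $C^\infty$ oval,
$$
\dim\{x:\beta(x)\geq\theta\}\leq\frac{185}{208}\,s(\theta),\qquad
\frac{578}{971}\leq\theta\leq\frac23\,.
$$
In particular, for almost every centre $x$ and every $\eps>0$,
$$
D(x,R)=O\big(R^{578/971+\eps}\big),\qquad 578/971=0.5952\ldots
$$
\end{corollary}

\subsection{The sphere problem}

\begin{theorem}\label{thm:ball}
If $\Omega$ is the unit ball in $\R^3$, then
$D(x,R)=O(R^{7/6+\eps})$ for almost every $x\in\T^3$ and every
$\eps>0$.
\end{theorem}

\begin{remark}
Unlike Theorem \ref{thm:upper}, Corollary \ref{cor:circle} and Theorem
\ref{thm:ball} are not expected to be sharp. The conjectural exponents
are $1/2$ and $1$, and we do not reach them.
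\end{remark}

\section{A weighted decoupling inequality}\label{dec}
\subsection{Planks}
The set $\Sigma=\{h=1\}$ is a closed $C^2$ hypersurface with positive
principal curvatures. The map $\xi\mapsto y_\xi:=\nabla h(\xi)$ is
bi-Lipschitz from $\Sigma$ onto $\partial\Omega$, and
$\nabla\rho(y_\xi)=\xi$, $\ \xi\cdot y_\xi=1$. By convexity and Taylor's
formula, for $\xi\in\Sigma$ and all nonzero $\zeta,z\in\R^d$,
\begin{equation}\label{taylor}
\begin{gathered}
|\nabla h(\zeta)-y_\xi|\lesssim|\zeta-\xi|,\qquad
0\leq h(\zeta)-\zeta\cdot y_\xi\lesssim|\zeta-\xi|^2,\\
0\leq\rho(z)-\xi\cdot z\lesssim|z-y_\xi|^2 .
\end{gathered}
\end{equation}

We write functions of $P=(x,R)$ as superpositions of the exponentials
$e(k\cdot x-\tau R)$, and call the support in $(k,\tau)$ the
{\it spectrum}. Fix $K\gtrsim1$. For $\xi\in\Sigma$ and $0<\de\leq1$
define a plank and a norm on $\R^{d+1}$ by
\begin{gather*}
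\Pi(\xi,\de):=\{(k,\tau):K/8\leq\tau\leq8K,\ |k-\tau\xi|\leq K\de,\
|h(k)-\tau|\leq K\de^2\},\\
\|(x,R)\|_{\xi,\de}:=K|\xi\cdot x-R|+K\de\,|x-Ry_\xi|+K\de^2|R| .
\end{gather*}
It follows from \eqref{taylor} that
\begin{equation}\label{norms}
\|Q\|_{\xi,\de}\lesssim\|Q\|_{\xi_0,\alpha}\lesssim K|Q|
\qquad\text{if}\quad\de\leq\alpha\leq1,\quad|\xi-\xi_0|\lesssim\alpha .
\end{equation}

We use the theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD} in
the following form. Let $\nu$ run over an $\alpha$-separated subset of
$\Sigma$, and let $u_\nu\in L^p(\R^d)$ have Fourier support in
$\{\zeta:|\zeta-\nu|\lesssim\alpha,\ |h(\zeta)-1|\lesssim\alpha^2\}$.
Then for every $\eps_1>0$
\begin{equation}\label{BD}
\Big\|\sum u_\nu\Big\|_p^p\ \lesssim\
\alpha^{-\eps_1}\Big(\sum\|u_\nu\|_p^2\Big)^{p/2}.
\end{equation}

\subsection{The inequality}
The next proposition is a variant of refined decoupling; see
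\cite{GIOW} and \cite{GMW} for the paraboloid and \cite{GGG} for cones.
We need it with weights and for $C^2$ cones, so we give a proof. The
approximation of a cone by cylinders is due to Pramanik and Seeger
\cite{PS}. Integrals without limits are taken over $\T^d\times\R$.

\begin{proposition}\label{prop:dec}
Let $\Xi\subset\Sigma$ be $\de$-separated. For $\xi\in\Xi$, let $f_\xi$
be a bounded function on $\T^d\times\R$ with spectrum in
$\Pi(\xi,\de)$, and let $\omega_\xi$ be a positive function on
$\T^d\times\R$ such that
\begin{equation}\label{temperate}
\omega_\xi(P+Q)\leq\omega_\xi(P)\,
\big(1+\de^{\eps}\|Q\|_{\xi,\de}\big)^{20},\qquad\forall P,Q .
\end{equation}
Then
\begin{equation}\label{weighted}
\int\Big|\sum f_\xi\Big|^p\Big(\sum\omega_\xi\Big)^{1-p/2}\ \lesssim\
\de^{-7\eps}\sum\int|f_\xi|^p\,\omega_\xi^{1-p/2}.
\end{equation}
In particular, taking constant weights $\omega_\xi=\|f_\xi\|_p^2$,
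\begin{equation}\label{plain}
\Big\|\sum f_\xi\Big\|_p^p\ \lesssim\
\de^{-7\eps}\Big(\sum\|f_\xi\|_p^2\Big)^{p/2}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\mu=\de^\eps$. We may assume that $\mu\leq1/4$, since otherwise
$\#\Xi\lesssim1$. Cut the range of $\tau$ smoothly into $O(\mu^{-1})$
intervals of length $\mu K$. Each cutoff acts by convolution in $R$
with a kernel bounded by $C\mu K(1+\mu K|R|)^{-\ell}$. By \eqref{norms}
and \eqref{temperate}, this convolution is bounded in
$L^p(\omega_\xi^{1-p/2})$. So, at the cost of a factor
$\mu^{-p}\leq\de^{-6\eps}$, we may assume that $|\tau-\tau_0|\leq\mu K$
on all the spectra, where $\tau_0\approx K$.

Let $m=2/\eps$ and $\alpha_j=\mu^{j/2}$, so that $\alpha_m=\de$. Put
$\Xi_m=\Xi$, and for $j<m$ let $\Xi_j$ be a maximal
$\alpha_j$-separated subset of $\Xi_{j+1}$. To each point of
$\Xi_{j+1}$ assign a parent in $\Xi_j$ within distance $\alpha_j$. For
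$\nu\in\Xi_j$, let $f^j_\nu$ and $\omega^j_\nu$ be the sums of $f_\xi$
and $\omega_\xi$ over the descendants $\xi\in\Xi_m$ of $\nu$. All of
these lie within $2\alpha_j$ of $\nu$. Set
$$
I_j:=\sum_{\nu\in\Xi_j}\int|f^j_\nu|^p\,(\omega^j_\nu)^{1-p/2}.
$$
Since $\#\Xi_0\lesssim1$, the left-hand side of \eqref{weighted} is
$O(I_0)$. It is enough to show that
$I_j\lesssim\de^{-\eps_1}I_{j+1}$ with $\eps_1=\eps/m$.

Fix $\xi_0\in\Xi_j$ and write $\alpha=\alpha_j$, $y_0=y_{\xi_0}$.
Choose a linear isomorphism $\mathcal L$ with
$|\mathcal LQ|\approx\mu\|Q\|_{\xi_0,\alpha}$ and a nonzero Schwartz
function $\psi$ on $\R^{d+1}$ with compact spectrum. Put
$\psi_B(P)=\psi(\mathcal L(P-B))$. Every $(k_1,\tau_1)$ in the spectrum
of $\psi_B$ satisfies
$|k_1\cdot x-\tau_1R|\lesssim\mu\|(x,R)\|_{\xi_0,\alpha}$. Taking here
$R=\xi_0\cdot x$, first with arbitrary $x$ and then with $x=y_0$, we
get
$$
|k_1-\tau_1\xi_0|\lesssim\mu K\alpha,\qquad
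|(k_1-\tau_1\xi_0)\cdot y_0|\lesssim\mu K\alpha^2 .
$$
Let $\nu$ be a child of $\xi_0$, and let $(k,\tau)$ lie in the spectrum
of $f_\nu^{j+1}$. By \eqref{taylor}, the vector $v=k/\tau-\xi_0$
satisfies $|v|\lesssim\alpha$ and $|v\cdot y_0|\lesssim\alpha^2$. The
affine projection
$(k,\tau)\mapsto\tau_0^{-1}(k-(\tau-\tau_0)\xi_0)$ takes
$(k+k_1,\tau+\tau_1)$ to
$$
\zeta=k/\tau+w,\qquad
w=(\tau/\tau_0-1)\,v+\tau_0^{-1}(k_1-\tau_1\xi_0).
$$
Here $|w|\lesssim\mu\alpha$ and $|w\cdot y_0|\lesssim\mu\alpha^2$.
Therefore $|\zeta-\nu|\lesssim\alpha_{j+1}$ and, by \eqref{taylor},
$$
h(\zeta)=h(k/\tau)+w\cdot y_0+O(\alpha|w|)=1+O(\alpha_{j+1}^2).
$$
Thus, after a linear change of variables, \eqref{BD} applies to the
functions $\psi_Bf^{j+1}_\nu$ on each hyperplane of a parallel family.
Fubini's theorem and H\"older's inequality give, with norms in
$L^p(\R^{d+1})$,
\begin{align*}
\|\psi_Bf^j_{\xi_0}\|_p^p
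&\lesssim\de^{-\eps_1}\Big(\sum_\nu\|\psi_Bf^{j+1}_\nu\|_p^2\Big)^{p/2}\\
&\leq\de^{-\eps_1}\,\omega^j_{\xi_0}(B)^{p/2-1}
\sum_\nu\|\psi_Bf^{j+1}_\nu\|_p^p\ \omega^{j+1}_\nu(B)^{1-p/2}.
\end{align*}
Divide by $\omega^j_{\xi_0}(B)^{p/2-1}$ and integrate over
$B\in\T^d\times\R$. By \eqref{norms} and \eqref{temperate}, each weight
$\omega$ appearing here satisfies
$$
\int_{\R^{d+1}}|\psi_B(P)|^p\,\omega(B)^{1-p/2}\,\dr B\ \approx\
|\det\mathcal L|^{-1}\,\omega(P)^{1-p/2}.
$$
Summing over $\xi_0$, we obtain $I_j\lesssim\de^{-\eps_1}I_{j+1}$.
\end{proof}

\subsection{Sampling}
Let $f$ be a bounded function on $\T^d\times\R$ with spectrum in a ball
of radius $O(K)$ about the origin. Let $g>0$ satisfy
$g(P+Q)\lesssim g(P)(1+K|Q|)^{20}$, and let $P_i=(x_i,R_i)$, where the
points $x_i\in\T^d$ are $K^{-1}$-separated. Then
\begin{equation}\label{sampling}
\sum_i|f(P_i)|^p\,g(P_i)^{1-p/2}\ \lesssim\
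K^{d+1}\int|f|^p\,g^{1-p/2}.
\end{equation}
Indeed, $f$ is reproduced by convolution with a kernel bounded by
$CK^{d+1}(1+K|Q|)^{-\ell}$. It remains to apply H\"older's inequality
and to sum over $i$.

\section{Proofs of the upper bounds}\label{upper}
\subsection{Dyadic decomposition}
As in \cite[Section 4.1]{LPS}, we split the counting function into its
convolution with a kernel whose Fourier transform is constant near the
origin, and a remainder. Let $\eta$ be a real even Schwartz function
with $\hat\eta=1$ on $[-\frac12,\frac12]$ and $\hat\eta=0$ outside
$[-1,1]$. Put $H(t)=\int_t^\infty\eta$ and
$$
N_K(x,R):=\sum_nH\big(K(\rho(n+x)-R)\big)
=\int_\R N(x,R-t/K)\,\eta(t)\,\dr t .
$$
We have $H(t)-H(t/2)=2\re\vf(t)$, where $\vf$ is a Schwartz function
and $\hat\vf$ is supported in $[\frac14,1]$. Hence
$N_K-N_{K/2}=2\re Z_K$, where
\begin{equation}\label{def:Z}
Z_K(x,R):=\sum_n\vf\big(K(\rho(n+x)-R)\big).
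\end{equation}
Fix $c_0\in(0,1)$ with $c_0\sup|\nabla\rho|\leq\frac12$. In this
section $K$ and $K_0$ take the values $2^jc_0$, $j\geq1$.

\begin{lemma}\label{lem:taub}
If $K_0\leq T$, then for every $x$
$$
\sup_{T\leq R\leq2T}|D(x,R)|\ \lesssim\ \frac{T^{d-1}}{K_0}
+\sum_{K\leq K_0}\ \sup_{T/2\leq R\leq3T}|Z_K(x,R)| .
$$
\end{lemma}

\begin{proof}
Denote the right-hand side by $E$. Let $R\in[T/2,3T]$ and
$G(z)=H(c_0(\rho(z)-R))$. Take a Schwartz function $\Phi$ on $\R^d$
such that $\hat\Phi=1$ near $\{|k|\leq\frac12\}$ and $\hat\Phi=0$ for
$|k|\geq1$. By Poisson's formula,
$$
\sum_n(G*\Phi)(n+x)=\int_{\R^d}G=|\Omega|R^d+O(1).
$$
For fixed $z$, the function
$v\mapsto H(c_0(\rho(z)-\nabla\rho(z)\cdot v-R))$ has Fourier support
in $\{|k|\leq\frac12\}$, so its integral against $\Phi$ equals $G(z)$.
Comparing it with $G(z-v)$ by Taylor's formula, we get
$$
|G-G*\Phi|(z)\lesssim T^{-1}(1+|\rho(z)-R|)^{-\ell}.
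$$
Consequently $N_{c_0}(x,R)=|\Omega|R^d+O(T^{d-2})$, and therefore
$N_{K_0}(x,R)=|\Omega|R^d+O(E)$ on $[T/2,3T]$.

Let $\eta_1\geq0$ be a Schwartz function with $\eta_1\geq1$ on $[-1,1]$
and $\hat\eta_1$ supported in $[-\frac12,\frac12]$. Since
$\eta_1'*\eta=\eta_1'$, for $2T/3\leq R\leq5T/2$ we have
$$
\sum_n\eta_1\big(K_0(\rho(n+x)-R)\big)
=-\int_\R\eta_1'(t)\,N_{K_0}(x,R+t/K_0)\,\dr t\ \lesssim\ E .
$$
So each shell of thickness $1/K_0$ in this range contains $O(E)$ points
$n+x$. Since $|H(t)-\mathbf 1_{t\leq0}|\lesssim(1+|t|)^{-\ell}$, it
follows that $|N-N_{K_0}|\lesssim E$ on $[T,2T]$.
\end{proof}

\subsection{Wave packets}\label{packets}
Let $K\leq T$, and put
$$
\de=(TK)^{-1/2},\qquad L=(T/K)^{1/2},\qquad
a=L^{d-1}/K,\qquad A=T^{d-1}/K .
$$
A shell of radius $T$ and thickness $1/K$ has volume $\approx A$. It
consists of almost flat caps of width $L$ and volume $\approx a$. Let
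$\Xi$ be a maximal $\de$-separated subset of $\Sigma$, and write
$$
\|(z,R)\|_\xi:=\|(z,R)\|_{\xi,\de}
=K|\xi\cdot z-R|+|z-Ry_\xi|/L+|R|/T .
$$
For $\xi\in\Xi$ introduce coordinates $u_0$ and $u=(u',u_d)$ by
$$
z=Tu_d\,y_\xi+Lu',\quad u'\perp\xi,\qquad u_0=K(\xi\cdot z-R).
$$
Then $|u_0|+|u|\approx\|(z,R)\|_\xi$. Choose smooth functions
$\chi_\xi(z)\geq0$ whose sum is at most $1$, and equals $1$ for
$T/4\leq\rho(z)\leq4T$, such that $\chi_\xi$ is supported where
$|u'|\lesssim1$, $u_d\approx1$ and has bounded derivatives in $u$. We
have
$$
F_\xi(z,R):=\chi_\xi(z)\,\vf\big(K(\rho(z)-R)\big)
=\chi_\xi\,\vf\big(u_0+q(u)\big),
$$
where $q(u)=\de^{-2}u_d\,\big(\rho(y_\xi+\de u'/u_d)-1\big)$. Since
$\nabla\rho(y_\xi)\cdot u'=0$, the function $q$ is bounded in $C^2$ on
the support of $\chi_\xi$.

Make a Littlewood--Paley decomposition in the variables $u$:
$F_\xi=\sum_JF_{\xi,J}$, $J=1,2,4,\ldots$, where $F_{\xi,J}$ has
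$u$-frequencies of size at most $J$. Its $u_0$-frequencies lie in
$[\frac14,1]$, and
\begin{equation}\label{packet}
|F_{\xi,J}(z,R)|\ \lesssim\ J^{-2}\,(1+\|(z,R)\|_\xi)^{-\ell}.
\end{equation}
If $\Omega$ is smooth, $J^{-2}$ can be replaced by $J^{-\ell}$. On the
spectrum of $F_{\xi,J}$ we have $K/4\leq\tau\leq K$,
$|k-\tau\xi|\lesssim J/L$ and $|k\cdot y_\xi-\tau|\leq J/T$. By
\eqref{taylor}, this spectrum lies in $\Pi(\xi,CJ\de)$. We keep only
$J\leq cT^{1/2}$, with $c$ so small that $CJ\de\leq1$ and
$|k|\approx K$ on the spectrum. Define
$$
f_{\xi,J}(x,R):=\sum_nF_{\xi,J}(n+x,R),\qquad
f_J:=\sum_{\xi\in\Xi}f_{\xi,J}\,.
$$

For $R\in[T/2,3T]$ and $\la\geq1$, the separation of the points $y_\xi$
and \eqref{taylor} imply that
\begin{equation}\label{overlap}
\begin{gathered}
\#\{\xi\in\Xi:\|(z,R)\|_\xi\leq\la\}\lesssim\la^{d-1},\\
\text{and this set is empty unless }\ |\rho(z)-R|\lesssim\la^2/K .
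\end{gathered}
\end{equation}
The last inequality holds for $O(\la^{2d}T^{d-1})$ points $z=n+x$. By
\eqref{packet}, the discarded values of $J$ contribute $O(T^{d-2})$,
and so
\begin{equation}\label{Z=f}
Z_K(x,R)=\sum_{J\leq cT^{1/2}}f_J(x,R)+O(T^{d-2}),\qquad
R\in[T/2,3T].
\end{equation}

As weights we shall use
$$
W_\xi(x,R):=\sum_n\big(1+T^{-\eps}\|(n+x,R)\|_\xi\big)^{-20},\qquad
g:=\sum_{\xi\in\Xi}W_\xi .
$$
Clearly,
\begin{equation}\label{W}
|f_{\xi,J}|\lesssim J^{-2}W_\xi,\qquad
\sum_\xi\int W_\xi\lessapprox\de^{1-d}\,Ta=TA .
\end{equation}
Since $\de\geq1/T$, these weights satisfy \eqref{temperate} with
$CJ\de$ in place of $\de$, and $g$ is admissible in \eqref{sampling}.
The set $\Xi$ splits into $O(J^{d-1})$ classes, each of them
$CJ\de$-separated. Proposition \ref{prop:dec} applies to the functions
$f_{\xi,J}$ within each class.

\subsection{Exceptional sets}\label{exceptional}
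Let $\theta\in[4/7,2/3]$ if $d=2$, and $\theta\in[7/6,2]$ if $d=3$.
Denote by $X_T$ the set of $x\in\T^d$ such that
$$
\sup_{0\leq R\leq4T}|D(x,R)|\leq T^{\theta+\eps},\qquad
\sup_{T\leq R\leq2T}|D(x,R)|\geq T^{\theta-\eps}.
$$
If $|\beta(x)-\theta|<\eps$, then $x\in X_T$ for infinitely many
$T=2^j$. Take $K_0\approx T^{d-1-\theta+2\eps}$. By Lemma
\ref{lem:taub}, for large $T$ the set $X_T$ is the union of the sets
$$
X_{T,K}:=\Big\{x\in X_T:\sup_{T/2\leq R\leq3T}|Z_K(x,R)|\geq
T^{\theta-2\eps}\Big\},\qquad K\leq K_0 .
$$
Let $\cN(T,K)$ be the largest cardinality of a $K^{-1}$-separated
subset of $X_{T,K}$. Then $X_{T,K}$ is covered by $\cN(T,K)$ balls of
radius $1/K$.

The upper bound in the definition of $X_T$ controls the weight $g$.
Indeed, for $x\in X_T$ and $R\in[T/2,3T]$, the number of $n$ with
$|\rho(n+x)-R|\lesssim\la^2/K$ is $O(\la^{2d}(A+T^{\theta+\eps}))$.
Since $A\gtrsim T^{\theta-2\eps}$ for $K\leq K_0$, we deduce from
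\eqref{overlap} that
\begin{equation}\label{g}
g(x,R)\lessapprox A,\qquad x\in X_T,\quad R\in[T/2,3T].
\end{equation}

\begin{proposition}\label{prop:cover}
Let $d=2$. Then $\cN(T,K)\lessapprox T^{4-6\theta}$. Moreover,
$X_{T,K}$ is empty unless $T^{2\theta-1}\lessapprox K$.
\end{proposition}

\begin{proof}
Now $a=L/K$ and $A=L^2$. Let
$$
\la_\xi:=\min_{v\in\Z^2\setminus0}\|(v,0)\|_\xi
=\min_{v\in\Z^2\setminus0}\big(K|\xi\cdot v|+|v|/L\big).
$$
We need three facts about this quantity. First, a given $v$ satisfies
$K|\xi\cdot v|\leq t$ for $O(1+tL/|v|)$ points $\xi\in\Xi$. Summing
over $0<|v|\leq tL$, we get
\begin{equation}\label{count}
\#\{\xi\in\Xi:\la_\xi\leq t\}\lesssim t^2L^2,\qquad t>0 .
\end{equation}
Second, the unit ball of the norm $\|(\cdot,0)\|_\xi$ has area
$\approx a$. By Minkowski's second theorem, any ball of radius $t$
contains $O(1+t/\la_\xi+t^2a)$ lattice points. Hence \eqref{packet}
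gives
\begin{equation}\label{sup}
\|f_{\xi,J}\|_\infty\lesssim J^{-2}(1+a+\la_\xi^{-1}),\qquad
\|f_{\xi,J}\|_1\lesssim J^{-2}\,Ta .
\end{equation}
Third, if $f_{\xi,J}\ne0$, then its spectrum contains a point with
$k\in\Z^2$, $|k|\approx K$ and $|k-\tau\xi|\lesssim J/L$. Taking for
$v$ the rotation of $k$ through a right angle, we see that
\begin{equation}\label{vanish}
f_{\xi,J}=0\quad\text{unless}\quad\la_\xi\lesssim J/a .
\end{equation}

Dyadic summation in $\la_\xi$, based on \eqref{count}--\eqref{vanish},
gives
$$
\|f_J\|_\infty\lesssim L^2(a^{-2}+a^{-1})=K^2+(TK)^{1/2}.
$$
For $K\leq T^{1/3}$ this and \eqref{Z=f} imply
$|Z_K|\lessapprox(TK)^{1/2}$ on $[T/2,3T]$, which proves the second
assertion. For $K>T^{1/3}$ that assertion is trivial, because
$\theta\leq2/3$.

Write $f_J=f_J'+f_J''$, where $f'_J$ is the sum over the $\xi$ with
$\la_\xi\leq1$. By \eqref{sup}, for such $\xi$
$$
\|f_{\xi,J}\|_6^2\lesssim J^{-4}(Ta)^{1/3}(a+\la_\xi^{-1})^{5/3}.
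$$
In view of \eqref{count} and \eqref{vanish},
$$
\sum_{\la_\xi\leq1}\|f_{\xi,J}\|_6^2\lesssim
J^{-4}(Ta)^{1/3}L^2\big((J/a)^2a^{5/3}+(J/a)^{1/3}\big)
\lesssim J^{-2}\,T^{1/3}A .
$$
Applying \eqref{plain} to each of the $O(J)$ classes and using the
Cauchy--Schwarz inequality, we obtain
$\|f_J'\|_6^2\lessapprox J^{-1}T^{1/3}A$. Thus
\begin{equation}\label{res}
\int|f_J'|^6\lessapprox TA^3 .
\end{equation}
If $\la_\xi>1$, the lattice is $1$-separated in the norm
$\|(\cdot,0)\|_\xi$, so that $W_\xi\lessapprox1$. Therefore
\eqref{weighted} and \eqref{W} yield
\begin{equation}\label{nonres}
\int|f_J''|^6g^{-2}\lessapprox
J^5\sum_{\la_\xi>1}\int|f_{\xi,J}|^6\,W_\xi^{-2}
\lessapprox J^{-7}\sum_\xi\int W_\xi\lessapprox TA .
\end{equation}

Let $\{x_i\}$ be a $K^{-1}$-separated subset of $X_{T,K}$. Choose
$R_i\in[T/2,3T]$ with $|Z_K(x_i,R_i)|\geq T^{\theta-2\eps}$. By
\eqref{Z=f}, one of the $O(\log T)$ functions $f_J'$, $f_J''$ has
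modulus at least $T^{\theta-3\eps}$ at $(x_i,R_i)$. Apply
\eqref{sampling} to $f'_J$ with the weight $1$ and to $f''_J$ with the
weight $g$. Together with \eqref{res}, \eqref{nonres} and \eqref{g},
this gives
$$
\cN(T,K)\,T^{6\theta}\lessapprox K^3\,TA^3=T^4 . \qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}\label{proof:upper}
Suppose that for some $t\in[0,2]$
\begin{equation}\label{criterion}
\cN(T,K)\lessapprox K^{t},\qquad\forall K\leq K_0 .
\end{equation}
By Proposition \ref{prop:cover}, only $K\geq T^{1/8}$ occur when $\eps$
is small and $T$ is large. Hence the series
$\sum_{T,K}\cN(T,K)K^{-t-C\eps}$ over dyadic $T$ and $K$ converges if
$C$ is large enough. It follows that
$$
\dim\{x:|\beta(x)-\theta|<\eps\}\leq t+C\eps .
$$
Proposition \ref{prop:cover} gives \eqref{criterion} with
$t=s(\theta)$, because $T^{4-6\theta}=(T^{2\theta-1})^{s(\theta)}$. The
constant $C$ does not depend on $\theta$. Now cover $[\theta,2/3]$ by
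finitely many intervals of radius $\eps$ centred in it, and use
\eqref{vdc} and the monotonicity of $s$. We obtain
$\dim\{\beta\geq\theta\}\leq s(\theta)+C\eps$, and it remains to let
$\eps\to0$. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
Put $b=\theta_0-\frac12$ and $\gamma=\frac12+3b=3\theta_0-1$. Since
$\beta\leq\theta_0$ everywhere, we may assume that
$\theta\leq\theta_0$. By the argument of the subsection
\ref{proof:upper}, it suffices to prove \eqref{criterion} with
$t=\gamma s(\theta)\leq2$. Let
$$
U=T^{\theta-1/2},\qquad K_*=U^{2/\gamma}.
$$
Then $K_*^t=T^{4-6\theta}=TU^{-6}$. Also $K_*^3\leq T$, because
$\theta\leq\theta_0\leq2/3$. For $K\geq K_*$, \eqref{criterion} follows
from Proposition \ref{prop:cover}. For $T^{1/8}\leq K\leq K_*$ we shall
prove that
\begin{equation}\label{halasz}
\cN(T,K)\lessapprox TU^{-6}(K/K_*)^3,
\end{equation}
which implies \eqref{criterion}. We use the Hal\'asz--Montgomery method
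\cite{Mo} with Huxley's subdivision \cite{Hu1}; the kernel is split as
in Bourgain's level set estimates \cite{Bo}.

Let $\psi$ be a Schwartz function with
$\hat\psi\in C_0^\infty(0,\infty)$, and let $Z_K^\psi$ be the sum
\eqref{def:Z} with $\psi$ in place of $\vf$. Poisson's formula and
stationary phase on $\partial\Omega$ (see \cite{Hl} or
\cite[Section 7.7]{Ho}) give, for $R\geq1$,
\begin{gather*}
Z_K^\psi(x,R)=e(1/8)\,R^{1/2}K^{-3/2}\,S^\psi(x,R)+O(1),\\
S^\psi(x,R):=\sum_k\sigma(k/K)\,\hat\psi(h(k)/K)\,e_k(x,R).
\end{gather*}
Here $e_k(x,R)=e(k\cdot x-Rh(k))$, and $\sigma$ is a smooth positive
function, homogeneous of degree $-\frac12$. On the other hand, all
moments of $\psi$ vanish, so that
$$
Z_K^\psi(x,R)=-\int_0^\infty K\psi'(K(r-R))\,D(x,r)\,\dr r+O(1)
=O(R^{\theta_0}).
$$
Choose $\hat\psi\geq0$ supported in $[\frac15,2]$ and equal to $1$ on
$[\frac14,1]$. Then $S^\psi$ has nonnegative coefficients,
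$S^\psi(-P)=\overline{S^\psi(P)}$, and
\begin{equation}\label{kernel}
|S^\psi(x,R)|\lesssim K^{3/2}|R|^{b},\qquad|R|\geq1 .
\end{equation}

For short times we use a Strichartz estimate. Let $P_i=(x_i,R_i)$,
where the $x_i$ are $K^{-1}$-separated and the $R_i$ lie in a unit
interval. Then, for sums over $K/5\leq h(k)\leq2K$,
\begin{equation}\label{strichartz}
\Big(\sum_i\Big|\sum_kc_k\,e_k(P_i)\Big|^6\Big)^{1/6}\lessapprox
K\Big(\sum_k|c_k|^2\Big)^{1/2}.
\end{equation}
To see this, multiply the inner sum by a band-limited Schwartz function
of $R$ that is at least $1$ on the interval, and apply \eqref{sampling}
and \eqref{plain} with $\de\approx K^{-1/2}$. The first inequality
costs a factor $K^{1/2}$. Each plank contains $O(K^{3/2})$ values of
$k$, so passing from its $L^6$ norm to its $L^2$ norm costs another
factor $K^{1/2}$.

Now let $P_1,\dots,P_m$ be points with $K^{-1}$-separated $x_i$, with
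$R_i\in[T/2,3T]$, $|R_i-R_j|\leq T_0$ and
$|Z_K(P_i)|\geq T^{\theta-2\eps}$. Then
$|S^\vf(P_i)|\gtrsim V:=T^{-2\eps}K^{3/2}U$. Choose unimodular $c_i$
with $c_iS^\vf(P_i)>0$. The Cauchy--Schwarz inequality in $k$ gives
$$
m^2V^2\ \lesssim\ K^2\sum_{i,j}c_i\overline{c_j}\,S^\psi(P_i-P_j).
$$
Sort the points according to the unit interval $[l,l+1)$ containing
$R_i$, and let $m_l$ be the number of points in the $l$th group. For
pairs in groups that are neither equal nor adjacent we use
\eqref{kernel}. Since $S^\psi$ is positive definite, the remaining
pairs contribute at most
$$
C\sum_l\ \sum_{K/5\leq h(k)\leq2K}\
\Big|\sum_{R_i\in[l,l+1)}c_i\,e_k(P_i)\Big|^2
\lessapprox K^2\sum_lm_l^{5/3}\leq K^2m^{5/3},
$$
by the dual form of \eqref{strichartz}. Thus
$$
m^2V^2\ \lesssim\ T^{C\eps}K^4m^{5/3}+K^{7/2}\,T_0^{\,b}\,m^2 .
$$
Take $T_0=T^{-5\eps/b}K_*^3$. Then
$K^{1/2}T_0^{\,b}\leq T^{-5\eps}U^2$, so for large $T$ the last term is
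absorbed by the left-hand side. We conclude that
$m\lessapprox K^{12}V^{-6}\lessapprox K^3U^{-6}$. The interval
$[T/2,3T]$ is covered by $O(T/T_0)$ intervals of length $T_0$, and
\eqref{halasz} follows. \qed

\subsection{Proof of Theorem \ref{thm:ball}}
Here $d=3$, $p=4$ and $\rho(z)=|z|$. Trivially $\beta\leq2$. We shall
show that
\begin{equation}\label{ball:goal}
|X_{T,K}|\lessapprox T^{7/3-2\theta},\qquad\theta\in[7/6,2],\quad
K\leq K_0 .
\end{equation}
By the Borel--Cantelli lemma, the set $\{|\beta-\theta|<\eps\}$ is then
null whenever $\theta>7/6$ and $\eps$ is small enough. This implies the
theorem. We consider three ranges of $K$.

\smallskip
\noindent{\it The range $K\leq T^{1/3}$.}
Adding the negligible term $\vf(K(-|z|-R))$ to $\vf(K(|z|-R))$, we
obtain a Schwartz function of $z$ with Fourier transform
$$
\frac2{|k|}\int_\R\vf(K(r-R))\,r\sin(2\pi|k|r)\,\dr r .
$$
This expression depends only on $|k|$ and $R$, vanishes unless
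$K/4\leq|k|\leq K$, and is $O(TK^{-2})$. Therefore
$$
\sup_{T/2\leq R\leq3T}|Z_K(x,R)|\lesssim
1+TK^{-2}\sum_{1\leq j\leq K^2}\Big|\sum_{|k|^2=j}e(k\cdot x)\Big| .
$$
By the Cauchy--Schwarz inequality and orthogonality, the $L^2(\T^3)$
norm of the right-hand side is $O(TK^{1/2})=O(T^{7/6})$. Chebyshev's
inequality gives \eqref{ball:goal}.

\smallskip
\noindent{\it The range $T^{1/3}\leq K\leq T^{2/3}$.}
Let $n_{\xi,J}$ be the number of $k\in\Z^3$ occurring in the spectrum
of $f_{\xi,J}$. By \eqref{packet}, the Fourier coefficients of
$f_{\xi,J}(\cdot,R)$ are $O(J^{-\ell}a\,(1+|R|/T)^{-\ell})$. Hence
\begin{equation}\label{ball:norms}
\|f_{\xi,J}\|_2^2\lesssim J^{-\ell}\,Ta^2n_{\xi,J},\qquad
\|f_{\xi,J}\|_4^4\lesssim J^{-\ell}\,Ta^4n_{\xi,J}^3 .
\end{equation}
Each $k$ occurs for $O(J^2)$ points $\xi$, so
$\sum_\xi n_{\xi,J}\lesssim J^2K^3$. Likewise, $\sum_\xi n_{\xi,J}^2$
is at most $O(J^2)$ times the number of pairs $k,k'$ of length
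$\approx K$ with $|k\times k'|\leq Y$, where
$Y\approx JK^2\de\lesssim K^2$.

There are $O(K^3+K^2Y^2)$ such pairs. Indeed, the number of parallel
pairs is $O(\sum_{0<|v|\lesssim K}K^2|v|^{-2})=O(K^3)$. Otherwise
$k\times k'=mw$ and $k=jv$, where $w,v$ are primitive and $j$ divides
$m$. The vector $v$ lies in the planar lattice $\Z^3\cap w^\perp$ of
covolume $|w|$, so there are $O(1+K^2j^{-2}|w|^{-1})$ choices for it.
After that, $k'$ is determined modulo $\Z v$, which leaves $O(j)$
choices. Finally,
$$
\sum_{m\geq1}\ \sum_{j\mid m}\ \sum_{0<|w|\leq Y/m}
\Big(j+\frac{K^2}{j|w|}\Big)\lesssim Y^3+K^2Y^2\lesssim K^2Y^2 .
$$

We have $K^2Y^2\approx J^2K^5/T$ and $a^2K^3=A$. Since
$(\sum n_{\xi,J}^{3/2})^2\leq\sum n_{\xi,J}\sum n_{\xi,J}^2$, the
estimates \eqref{plain} and \eqref{ball:norms} give
$$
\int|f_J|^4\lessapprox TA^2\,(1+K^2/T).
$$
By \eqref{Z=f} and \eqref{sampling},
$$
|X_{T,K}|\lesssim K^{-3}\cN(T,K)\lessapprox
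T^{5-4\theta}\Big(\frac1K+\frac KT\Big)\lesssim T^{14/3-4\theta}.
$$
As $\theta\geq7/6$, this implies \eqref{ball:goal}.

\smallskip
\noindent{\it The range $K\geq T^{2/3}$.}
A box of dimensions $\la K^{-1}\times\la L\times\la L$ with $\la\geq1$
contains $O(\la^3L^2)$ lattice points, so $W_\xi\lessapprox L^2$. From
\eqref{weighted}, \eqref{W} and \eqref{ball:norms} we get
$$
\int|f_J|^4g^{-1}\lessapprox J^6\sum_\xi\int|f_{\xi,J}|^2\,W_\xi
\lessapprox L^2\,TA .
$$
Now \eqref{Z=f}, \eqref{sampling} and \eqref{g} yield
$$
|X_{T,K}|\lessapprox KL^2\,TA^2\,T^{-4\theta}=T^{6-4\theta}K^{-2}
\leq T^{14/3-4\theta}.
$$
This completes the proof of \eqref{ball:goal}. \qed

\section{Proof of the lower bound}\label{lower}
\subsection{Fourier transform of a perturbed oval}
In this section $d=2$ and $K$ is a large integer. Let $\rr=h+h''$ be
the radius of curvature as a function of the normal angle. We write
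$\rr(k)$ for its value at the angle $\arg k$.

\begin{lemma}\label{lem:ft}
Let $0<\de\leq1/2$, and assume that $\rr\approx1$ and
$|\rr^{(j)}|\lesssim\de^{-j}$ for all $j$. Then, for $r=|k|>0$,
\begin{multline*}
\hat{\mathbf 1}_\Omega(k)=\frac1{2\pi r^{3/2}}
\Big(\rr(k)^{1/2}\,e\big(\tfrac38-h(k)\big)
+\rr(-k)^{1/2}\,e\big(h(-k)-\tfrac38\big)\\
+O\big(\min\{1,(r\de^2)^{-1}\}\big)\Big).
\end{multline*}
The constant depends only on the constants in the assumptions.
\end{lemma}

\begin{proof}
We may assume that $\arg k=0$. By the divergence theorem,
$$
\hat{\mathbf 1}_\Omega(k)=\frac i{2\pi r}\int_0^{2\pi}
e(-r\Phi(t))\,\rr(t)\cos t\,\dr t,\qquad\Phi'(t)=-\rr(t)\sin t,
$$
where $\Phi(t)$ is the first coordinate of the boundary point with
normal angle $t$. The ratio of the amplitude to $\Phi'$ equals
$-\cot t$. Hence one integration by parts outside the
$r^{-1/2}$-neighbourhood of $\{0,\pi\}$ shows that the integral is
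$O(r^{-1/2})$. This settles the case $r\de^2\leq1$.

Let $r\de^2>1$, and cut out smoothly the $\de$-neighbourhoods of $0$
and $\pi$. At distance $u\gtrsim\de$ from these points, each
integration by parts gains a factor $(ru\de)^{-1}$. So the outer part
of the integral is $O(r^{-2}\de^{-3})$, which is acceptable. Near $0$
substitute $t=\de v$. Apart from a constant, the phase becomes $r\de^2$
times a function whose derivative is
$-\rr(\de v)\,\de^{-1}\sin(\de v)$. This function is uniformly smooth,
and its only critical point is uniformly nondegenerate. The same holds
near $\pi$. The stationary phase formula \cite[Theorem 7.7.5]{Ho} now
gives the two main terms, with relative error $O((r\de^2)^{-1})$.
\end{proof}

\subsection{Alignment of phases}
Fix a badly approximable vector $\alpha\in\R^2$, for instance
$(2^{1/3},4^{1/3})$. By the transference theorem
\cite[Chapter V]{Ca}, for every integer $M\geq1$
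\begin{equation}\label{dense}
\text{the points }\alpha,2\alpha,\dots,M\alpha\ \text{ are }\
CM^{-1/2}\text{-dense in }\T^2 .
\end{equation}
Fix also an even function $w\in C_0^\infty(-1,1)$ with $w\geq0$,
$\hat w\geq0$ and $\hat w(0)=1$. Put
\begin{gather*}
R_K=K^3\log K,\qquad r_K=(K\log K)^{-1},\\
\cA_K(x,R):=\int_\R\frac{D(x,R+t/K)}{(R+t/K)^{1/2}}\,w(t)\,\dr t .
\end{gather*}
The function $\cA_K(x,R)$ is jointly continuous in $x$ and $h$.
Therefore the set $\cG_K$ of ovals such that
\begin{equation}\label{GK}
\cA_K(x,mR_K)<-\frac{K^{1/2}}{\log K}\quad\text{whenever}\quad
1\leq m\leq K^3,\quad\dist(x,m\alpha)\leq r_K,
\end{equation}
is open. The following construction is a Fourier-side version of
Jarn\'{\i}k's \cite{Ja}.

\begin{lemma}\label{lem:dense}
For every $C^\infty$ oval with support function $h_0$ there are ovals
in $\cG_K$, defined for all large $K$, whose support functions converge
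to $h_0$ in $C^2$.
\end{lemma}

\begin{proof}
Let $\Lambda=(\log K)^{1/10}$ and $\de=(2\Lambda K)^{-2}$. Let
$\mathcal V$ be the set of primitive vectors $v\in\Z^2$ with
$K/\Lambda\leq|v|\leq\Lambda K$. Their arguments are $4\de$-separated.
Take $\chi\in C_0^\infty(-1,1)$ with $\chi(0)=1$ and set
$$
h(t)=h_0(t)+\sum_{v\in\mathcal V}c_v\,
\chi\Big(\frac{t-\arg v}{\de}\Big),\qquad0\leq c_v<\frac1{R_K|v|}\,.
$$
Since $h(v)=|v|\,h(\arg v)$, we can choose the numbers $c_v$ so that
\begin{equation}\label{align}
R_K\,h(v)\equiv v\cdot\alpha\pmod1,\qquad\forall v\in\mathcal V .
\end{equation}
We have $\|h-h_0\|_{C^2}\lesssim\Lambda^5K^3/R_K\to0$, and the
assumptions of Lemma \ref{lem:ft} hold uniformly in $K$.

The Fourier coefficients of $D(\cdot,R)$ are
$R^2\,\hat{\mathbf 1}_\Omega(Rk)$, $k\ne0$. For $R\geq R_K/2$,
$$
\sum_{k\ne0}|k|^{-3/2}\min\{1,(R|k|\de^2)^{-1}\}
\lesssim(R_K\de^2)^{-1/2}=o(K^{1/2}).
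$$
Hence Lemma \ref{lem:ft} gives, uniformly in $x$ and $R\geq R_K$,
$$
\cA_K(x,R)=\sum_{k\ne0}q_k
\cos\Big(2\pi\big(k\cdot x-Rh(k)\big)+\frac{3\pi}4\Big)+o(K^{1/2}),
$$
where $q_k=\pi^{-1}\rr(k)^{1/2}|k|^{-3/2}\,\hat w(h(k)/K)\geq0$ and
$\sum q_k\approx K^{1/2}$.

The vectors with $|k|>\Lambda K$ contribute $o(K^{1/2})$. The multiples
of primitive vectors shorter than $K/\Lambda$ contribute
$O((K/\Lambda)^{1/2})$. Every other $k$ is a positive multiple of some
$v\in\mathcal V$, and $|k|\leq\Lambda K$. If $R=mR_K$ and
$\dist(x,m\alpha)\leq r_K$, then for these $k$, by \eqref{align},
$$
k\cdot x-Rh(k)\in\Z+O(\Lambda/\log K).
$$
So all the corresponding cosines equal $-2^{-1/2}+o(1)$, and
\eqref{GK} holds for large $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
By Lemma \ref{lem:dense}, the open set $\bigcup_{K\geq j}\cG_K$ is
dense for every $j$. Thus a generic oval belongs to $\cG_K$ for all $K$
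in some infinite set $\mathcal K$. Fix such an oval. Let
$\theta\in[3/5,2/3]$ and $s=s(\theta)$, so that
$\theta=\frac12+\frac1{2(3+s)}$. Put
$M_K=\lceil r_K^{-s}\log K\rceil$; then $M_K\leq K^3$ for large $K$.
Let $E_s$ be the set of points that lie in infinitely many of the open
discs
$$
B(m\alpha,r_K),\qquad K\in\mathcal K,\quad1\leq m\leq M_K .
$$
If $x$ lies in such a disc, then by \eqref{GK} there is a radius $R$
with $K^3\leq R\leq K^{3+s+o(1)}$ and
$$
D(x,R)\leq-(RK)^{1/2}/\log K .
$$
Consequently $\beta\geq\theta$ on $E_s$. By \eqref{dense}, for each
large $K$ the discs $B(m\alpha,r_K^{s/2})$, $m\leq M_K$, cover the
torus.

If $s=2$, this means that $E_s=\T^2$. Hence $\beta\geq3/5$ everywhere,
and $\beta=3/5$ almost everywhere by Theorem \ref{thm:upper}.

If $s=0$, then $E_s$ is a dense $G_\de$ set, because $M_K\to\infty$. On
this set $\beta=2/3$ by \eqref{vdc}, and the level set
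$\{\beta=2/3\}$ has dimension zero by Theorem \ref{thm:upper}.

Let $0<s<2$. We use the mass transference principle of Beresnevich and
Velani \cite{BV}: if $r_i\to0$ and almost every point lies in
infinitely many of the discs $B(x_i,r_i^{s/2})$, then the set of points
lying in infinitely many of the discs $B(x_i,r_i)$ has infinite
$\mathcal H^s$-measure in every disc. It shows that
$\mathcal H^s(E_s\cap B)=\infty$. By Theorem \ref{thm:upper}, the set
$\{\beta>\theta\}$ is a countable union of sets of dimension less than
$s$, and is therefore $\mathcal H^s$-null. Hence
$$
\mathcal H^s\{x\in B:\beta(x)=\theta\}=\infty .
$$
So this set has dimension at least $s$, and Theorem \ref{thm:upper}
gives the opposite inequality. \qed

\end{document}
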